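\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof: }}
\newcommand{\pfof}[1]{\par\smallskip\noindent{\it Proof of Theorem \ref{#1}: }}
\newcommand{\pff}{\hfill$\square$\par\medskip}
\newcommand{\numbered}[1]{\refstepcounter{prop}\paragraph{#1 \theprop}}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}

\title{The homogeneous Banach space problem for quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Banach space is called {\em quotient homogeneous} if it is isomorphic to each of its infinite dimensional quotients. We prove that $\ell_2$ is, up to isomorphism, the only separable infinite dimensional quotient homogeneous space. More generally, a separable infinite dimensional Banach space either has a reflexive quotient with an unconditional basis, or has continuum many pairwise non-isomorphic quotients. The main step is a version of Gowers' dichotomy for quotients of near Hilbert spaces, which are not assumed to be reflexive or to have separable dual.
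\end{abstract}

\section{Introduction}

In his book of 1932, S. Banach asked whether $\ell_2$ is the only Banach space isomorphic to all of its infinite dimensional closed subspaces. The history of this question is told in \cite{Ca}. Its solution depends on a theorem of W.T. Gowers \cite{G}.

In this paper scalars are real. Unless the contrary is stated, spaces, subspaces and quotients are infinite dimensional and subspaces are norm closed. We write $[x_n]$ for the norm closed span of a sequence. A space is {\em decomposable} if it is the topological direct sum of two subspaces, and {\em hereditarily indecomposable (HI)} if none of its subspaces is decomposable.

\begin{theo}\label{gowers}(Gowers' Dichotomy Theorem)
Every Schauder basis has a block sequence which either is unconditional or spans an HI space.
\end{theo}

Gowers and B. Maurey had shown that an HI space is not isomorphic to its hyperplanes \cite{GM}. R. Komorowski and N. Tomczak-Jaegermann proved that a space contains $\ell_2$ if all of its subspaces have an unconditional basis \cite{KT}. These three results together answer Banach's question.

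\begin{theo}\label{homog}(Homogeneous Space Theorem)
A Banach space which is isomorphic to all of its subspaces is isomorphic to $\ell_2$.
\end{theo}

\subsection{Homogeneity for quotient spaces}

Call a space {\em quotient homogeneous} if it is isomorphic to all of its quotients. The dual form of Banach's problem asks whether a separable quotient homogeneous space must be isomorphic to $\ell_2$.

For a reflexive space $X$ it is enough to apply Theorem \ref{homog} to $X^*$. In general, the quotients of $X$ correspond only to the $w^*$-closed subspaces of $X^*$. When $X^*$ is separable, a theorem of W.B. Johnson and H.P. Rosenthal \cite{JR} provides a $w^*$-closed subspace inside every subspace of $X^*$, so that Theorem \ref{gowers} can still be transferred to quotients. But there are separable spaces all of whose quotients have non-separable dual (see \cite{AAT} and the introduction of \cite{A}). We know of no earlier treatment of the problem which covers such spaces.

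More is known about subspaces than Theorem \ref{homog}. A separable space has continuum many non-isomorphic subspaces if it has no minimal subspace \cite{F2}, or if its type and cotype are not arbitrarily close to $2$ \cite{Cu}. See \cite{CRF} for further results of this kind. They apply to quotients by duality when the space is reflexive. Our task is therefore to find a reflexive quotient.

The role of HI spaces will be played by the {\em quotient indecomposable (QI)} spaces, those with no decomposable quotient. Every quotient of a QI space is clearly QI.

\subsection{Angles between spaces of functionals}

Let $\W(X)$ be the set of infinite dimensional $w^*$-closed subspaces of $X^*$. We identify each $W\in\W(X)$ with the dual of the quotient $X/W_\perp$, where $W_\perp$ is the annihilator of $W$ in $X$. For subspaces $U,V$ of $X^*$ we use the angle
$$a(U,V)=\inf\{\norm{u-v}: u\in U,\ \norm{u}=1,\ v\in V\}.$$
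It is positive exactly when $U+V$ is a topological direct sum.

If $U,V\in\W(X)$, the adjoint of the natural map $X\to X/U_\perp\oplus X/V_\perp$ is $(u,v)\mapsto u+v$. The map is onto if and only if its adjoint is bounded below. Therefore
\begin{equation}\label{qi}
X \text{ is QI}\quad\Longleftrightarrow\quad a(U,V)=0 \text{ for all } U,V\in\W(X).
\end{equation}

We shall use Helly's lemma in the following form. If $H\subset X^*$ is finite dimensional and $\eta>0$, then each $\varphi\in H^*$ is the evaluation at some $x\in X$ with $\norm{x}\leq(1+\eta)\norm{\varphi}$. The next selection lemma is also standard.

\begin{lemm}\label{select}
Let $U\in\W(X)$ and let $\rho$ be a seminorm on $U$. Assume that for every finite dimensional $F\subset X$, the infimum of $\rho$ on the unit sphere of $U\cap F^\perp$ is $0$. Then for each $\epsilon>0$ there are $u_n\in U$ and $x_n\in X$ such that $u_m(x_n)=\delta_{mn}$ and $\sum_n\norm{x_n}\rho(u_n)<\epsilon$.
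\end{lemm}

\pf Suppose that normalized $u_i$ and vectors $x_i$ have been chosen for $i<n$, and put $c_n=2(1+\sum_{i<n}\norm{x_i})$. Choose a normalized $u_n\in U$ vanishing on $x_1,\ldots,x_{n-1}$, with $\rho(u_n)<2^{-n}\epsilon/c_n$. Take $y\in X$ with $\norm{y}\leq2$ and $u_n(y)=1$, and let $x_n=y-\sum_{i<n}u_i(y)x_i$. Biorthogonality is preserved and $\norm{x_n}\leq c_n$. \pff

The following counterpart of the result of Gowers and Maurey belongs to semi-Fredholm theory (compare \cite{W}). We include a proof for real scalars.

\begin{prop}\label{proper}
If $X$ is QI and $M\neq\{0\}$ is a closed subspace of $X$, possibly finite dimensional, then $X/M$ is not isomorphic to $X$.
\end{prop}

\pf Otherwise there is a surjective operator $T$ on $X$ with non-zero kernel. Then $J=T^*$ is bounded below and not onto, so it has negative index, possibly $-\infty$. The index is locally constant on the set of upper semi-Fredholm operators, those with closed range and finite dimensional kernel (\cite{Ka}, Theorem IV.5.17). Since $I$ and $-I$ have index $0$, both segments $[J,I]$ and $[J,-I]$ leave this set. So there are $\lambda<0<\mu$ such that neither $J-\lambda$ nor $J-\mu$ is bounded below on any finite codimensional subspace.

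Let $0<\epsilon<(\mu-\lambda)/2$ and apply Lemma \ref{select} to $X^*$ with $\rho(f)=\norm{(J-\lambda)f}$. The operator $f\mapsto\sum_n f(x_n)(J-\lambda)u_n$ is $w^*$-continuous and has norm less than $\epsilon$. It agrees with $J-\lambda$ on each $u_n$, hence on their $w^*$-closed span $U$. Thus $J-\lambda$ has norm less than $\epsilon$ on $U$. In the same way $J-\mu$ has norm less than $\epsilon$ on some $V\in\W(X)$. For $u\in U$ and $v\in V$,
$$(\mu-\lambda)u=(J-\lambda)u-(J-\mu)v-(J-\mu)(u-v).$$
Using $\norm{v}\leq\norm{u}+\norm{u-v}$, we get
$$(\mu-\lambda-2\epsilon)\norm{u}\leq(\norm{J-\mu}+\epsilon)\norm{u-v}.$$
So $a(U,V)>0$, which contradicts (\ref{qi}). \pff

\subsection{Block quotients and near Hilbert spaces}

V. Ferenczi \cite{F1} brought Ramsey methods to quotients of subspaces. His idea was to record such a space by its functionals as well as by its vectors, to cut both into successive blocks, and to stabilize among the resulting objects. He proved that every space has a quotient of a subspace which either has an unconditional basis or satisfies an indecomposability condition {\em restricted} to quotients formed from blocks. Proposition \ref{restricted} is a similar statement for quotients. Since we may not pass to subspaces, we use only blocks of functionals, and the Ramsey step is then supplied by Theorem \ref{gowers}.

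If $X$ has a basis $(e_n)$, let $X_*=[e_n^*]$. A {\em block quotient} of $X$ is a space $X/[g_k]_\perp$, where $(g_k)$ is a block sequence of $(e_n^*)$. By analogy with \cite{F1}, we say that a space $X$ with a basis has the {\em restricted QI property} if $X_*$ is HI. In other words, the angles in (\ref{qi}) are required to vanish for subspaces of $X_*$ instead of members of $\W(X)$.

\begin{prop}\label{restricted}
Every separable space has a quotient $Y$ with a basis such that either the basis is unconditional or $Y$ has the restricted QI property.
\end{prop}

\pf Every separable space has a quotient with a basis \cite{JR}. So let $X$ have a basis $(e_n)$, with partial sum projections $P_n$. By Theorem \ref{gowers} there is a block sequence $(g_k)$ of $(e_n^*)$ which is unconditional or spans an HI space. Let $Y=X/[g_k]_\perp$.

Choose a multiple $x_k$ of a basis vector such that $g_k(x_k)=1$, and let $y_k$ be its class in $Y$. Then $g_j(y_k)=\delta_{jk}$. If $m_k$ is the maximum of the support of $g_k$, then for every $x\in X$,
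$$P_{m_k}x-\sum_{j\leq k}g_j(x)x_j\in[g_j]_\perp.$$
Letting $k\to\infty$, we see that $(y_k)$ is a basis of $Y$ with coordinate functionals $(g_k)$. Finally, a basis is unconditional if its coordinate functionals are. \pff

The difficulty is to remove the word ``restricted'', since a member of $\W(Y)$ may lie at a positive angle from $Y_*$. An example from \cite{AAT}, recalled in the last section of \cite{F1}, shows that quotients formed from blocks can be very different from general ones. We shall overcome this under a local assumption.

A space is {\em near Hilbert} if it has type $p$ and cotype $q$ for all $p<2<q$. We need three classical facts about this notion.

\begin{itemize}
\item[(A)] $X$ is near Hilbert if and only if $X^*$ is, by the duality of type and cotype in spaces of non-trivial type \cite{P}. In particular the property passes to quotients.
\item[(B)] If $Z$ has type $p$ and cotype $q$, there is a constant $c$ such that $d(E,\ell_2^n)\leq c\,n^{1/p-1/q}$ for all $n$ and all $n$-dimensional $E\subset Z$ \cite{KRT}. Here $d$ is the Banach--Mazur distance.
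\item[(C)] If $Z$ is not near Hilbert, there is $p\in[1,\infty]$, $p\neq2$, such that $\ell_p$ is finitely representable in every finite codimensional subspace of $Z$. This is the Maurey--Pisier theorem \cite{MP}, since these subspaces have the same types and cotypes as $Z$.
\end{itemize}

Our results are the following.

\begin{theo}\label{main}
Every separable quotient homogeneous Banach space is isomorphic to $\ell_2$.
\end{theo}

\begin{theo}\label{count}
Every separable Banach space either has a reflexive quotient with an unconditional basis, or has continuum many pairwise non-isomorphic quotients.
\end{theo}

\begin{theo}\label{dicho}
Every separable near Hilbert space has a quotient $Y$ with a basis which satisfies one of two mutually exclusive properties:

i) $Y$ is reflexive and the basis is unconditional,

ii) $Y$ is quotient indecomposable.
\end{theo}

The new ingredient is in the proof of Theorem \ref{dicho}. Suppose that a $w^*$-closed space $U$ lies at a positive angle from $Y_*$. Then any finite matrix of evaluations which occurs in $U$ also occurs in $Y_*$, tensored with a triangular matrix of arbitrary size. If this can be repeated with a fixed constant, Euclidean distances grow like a power of the dimension, which (B) forbids. A stabilization argument then gives a quotient in which no such $U$ exists.

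Tensor powers of triangular matrices were used by W.J. Davis, Johnson and J. Lindenstrauss \cite{DJL} to measure degrees of non-reflexivity, and Lemma \ref{raise} is a $w^*$ variant of their argument. For spaces which are not near Hilbert we adapt to quotients the constructions of \cite{S,JS,Cu}.

\section{Proof of the theorems}

\subsection{Gaps and their stabilization}

\begin{defi}
Let $C\geq1$. A $C$-gap is a pair $(N,U)$, where $N$ is a subspace of $X^*$ and $U\in\W(X)$, such that

i) $a(U,N)\geq1/C$,

ii) for every $u\in U$ and every finite dimensional $F\subset X$, there is $g\in N$ with $g_{|F}=u_{|F}$ and $\norm{g}\leq C\norm{u}$.

A gap is a $C$-gap for some $C$. We say that $W\in\W(X)$ contains the gap if $N\cup U\subset W$.
\end{defi}

A $C$-gap for a quotient of $X$ is also a $C$-gap for $X$, since finite dimensional subspaces of $X$ have finite dimensional images in the quotient.

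\begin{lemm}\label{raise}
Let $(N,U)$ be a $C$-gap, $A$ a finite set and $m\in\N$. For $a,b\in A$ let $u_a\in U$ and $x_b\in X$, with $\norm{u_a}\leq\alpha$ and $\norm{x_b}\leq\beta$. Then there are $g_{i,a}\in N$ and $x_{j,b}\in X$, for $1\leq i,j\leq m$, such that $\norm{g_{i,a}}\leq C\alpha$, $\norm{x_{j,b}}\leq2C\beta$, and
$$g_{i,a}(x_{j,b})=\begin{cases}u_a(x_b)&\text{if } j\leq i,\\ 0&\text{if } j>i.\end{cases}$$
\end{lemm}

\pf By i), the formula $\varphi_b(u+g)=u(x_b)$, for $u\in U$ and $g\in N$, defines a functional on $U+N$ of norm at most $C\beta$. We construct $(x_{i,b})_b$ and then $(g_{i,a})_a$, by induction on $i$.

Apply Helly's lemma to $\varphi_b$ on the span of all the $u_a$ and all the $g_{l,a}$ with $l<i$. This gives $x_{i,b}$ of norm at most $2C\beta$ such that
$$u_a(x_{i,b})=u_a(x_b),\qquad g_{l,a}(x_{i,b})=0\qquad(a\in A,\ l<i).$$
Next, ii) gives $g_{i,a}\in N$ of norm at most $C\alpha$ which agrees with $u_a$ on all the $x_{j,b}$ with $j\leq i$. For these $j$ we have $g_{i,a}(x_{j,b})=u_a(x_{j,b})=u_a(x_b)$. \pff

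\begin{lemm}\label{growth}
Let $X$ be near Hilbert, $W_0\in\W(X)$ and $C\geq1$. Then some $W\in\W(X)$ with $W\subset W_0$ contains no $C$-gap.
\end{lemm}

\pf Assume that every such $W$ contains a $C$-gap. Fix an integer $m$ with $\log m\geq1+4\pi C^2$, and let $I=\{1,\ldots,m\}$. For $a,b\in I^k$, write $b\leq a$ if $b_r\leq a_r$ for all $r\leq k$.

We claim that for every $k\geq0$ and every $W\in\W(X)$ with $W\subset W_0$, there are $u_a\in W$ and $x_b\in X$, for $a,b\in I^k$, such that
$$\norm{u_a}\leq C^k,\qquad\norm{x_b}\leq2(2C)^k,\qquad u_a(x_b)=\begin{cases}1&\text{if } b\leq a,\\0&\text{otherwise.}\end{cases}$$
For $k=0$, take a normalized $u\in W$ and $x$ with $\norm{x}\leq2$ and $u(x)=1$. To pass from $k$ to $k+1$, take a $C$-gap $(N,U)$ contained in $W$, apply the induction hypothesis to $U$, and then apply Lemma \ref{raise}. This proves the claim.

We test these families against the Hilbert matrix, as in \cite{KP}. Let $h_{ij}=(i-j+1/2)^{-1}$ for $i,j\in I$. This matrix has norm at most $\pi$ on $\ell_2^m$, since the numbers $(d+1/2)^{-1}$, $d\in\mathbb Z$, are the Fourier coefficients of a function of constant modulus $\pi$. Also
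$$\sum_{j\leq i}h_{ij}=\sum_{d=0}^{m-1}\frac{m-d}{d+1/2}\geq\sum_{r=1}^m\frac{m+1-r}{r}\geq m(\log m-1).$$
Its tensor power $H_{ab}=\prod_{r\leq k}h_{a_rb_r}$ has norm at most $\pi^k$.

Let $E$ be the span of the $u_a$, $a\in I^k$, and let $D$ be its distance to Euclidean space. Choose a Euclidean norm on $E$ with $\norm{e}\leq|e|\leq D\norm{e}$. As a functional on $(E,|\cdot|)$, each $x_b$ has norm at most $\norm{x_b}$. Therefore
\begin{align*}
m^k(\log m-1)^k&\leq\sum_{a,b}H_{ab}\,u_a(x_b)
\leq\pi^k\Big(\sum_a|u_a|^2\Big)^{1/2}\Big(\sum_b\norm{x_b}^2\Big)^{1/2}\\
&\leq2\,m^k(2\pi C^2)^kD.
\end{align*}
By the choice of $m$, this gives $D\geq2^{k-1}$.

On the other hand $\dim E\leq m^k$. Choose $p<2<q$ with $m^{1/p-1/q}\leq3/2$. By (A) and (B), $D\leq c\,(3/2)^k$ with $c$ independent of $k$. For large $k$ this is a contradiction. \pff

\begin{prop}\label{nogap}
If $X$ is near Hilbert, then some $W\in\W(X)$ contains no gap.
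\end{prop}

\pf By Lemma \ref{growth} there are $W_1\supset W_2\supset\cdots$ in $\W(X)$ such that $W_n$ contains no $n$-gap. Choose linearly independent $f_n\in W_n$. Let $T_n\subset W_n$ be the $w^*$-closed span of $(f_k)_{k\geq n}$, and let $W=T_1$. The sum of $T_n$ and the span of $f_1,\ldots,f_{n-1}$ is $w^*$-closed, so it equals $W$. Thus $T_n$ is $w^*$-closed and of finite codimension in $W$. Hence $T_n=W\cap F_n^\perp$ for some finite dimensional $F_n\subset X$.

Suppose that $W$ contains a $C$-gap $(N,U)$, and take $n\geq C$. The pair $(N\cap F_n^\perp,U\cap F_n^\perp)$ clearly satisfies i). It also satisfies ii). Indeed, given $u\in U\cap F_n^\perp$ and $F$, apply ii) for $(N,U)$ to $F+F_n$. The resulting $g$ vanishes on $F_n$ because $u$ does. We have found an $n$-gap contained in $W_n$, a contradiction. \pff

\subsection{A dichotomy theorem for quotients}

\begin{prop}\label{unrestrict}
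Let $Y$ be a space with a basis such that $Y^*$ contains no gap. If $Y$ has the restricted QI property, then $Y$ is QI.
\end{prop}

\pf Let $P_n$ be the partial sum projections and $K=\sup_n\norm{P_n}$. Let $u\in Y^*$ be non-zero and let $F\subset Y$ be finite dimensional. The functionals $P_n^*u\in Y_*$ have norm at most $K\norm{u}$ and converge to $u$ on $F$. The restriction map $Y_*\to F^*$ is onto, hence open. Correcting $P_n^*u$ for large $n$ by a small element of $Y_*$, we obtain $g\in Y_*$ with $g_{|F}=u_{|F}$ and $\norm{g}\leq(K+1)\norm{u}$. So every pair $(Y_*,U)$ with $U\in\W(Y)$ satisfies condition ii) in the definition of a $(K+1)$-gap. As there are no gaps,
\begin{equation}\label{touch}
a(U,Y_*)=0\quad\text{for every } U\in\W(Y).
\end{equation}

Fix $U,V\in\W(Y)$ and $0<\epsilon<1/4$. Applying (\ref{touch}) to the spaces $U\cap F^\perp$, we see that the distance to $Y_*$ satisfies the hypothesis of Lemma \ref{select} on $U$. So there are $u_n\in U$, $x_n\in Y$ and $h_n\in Y_*$ with
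$$u_m(x_n)=\delta_{mn},\qquad\sum_n\norm{x_n}\norm{h_n-u_n}<\epsilon.$$
The operator $Sf=\sum_nf(x_n)(h_n-u_n)$ on $Y^*$ has norm less than $\epsilon$, and the isomorphism $I+S$ maps the subspace $[u_n]$ of $U$ into $Y_*$. Likewise there is $S'$ of norm less than $\epsilon$ such that $I+S'$ maps a subspace $[v_n]$ of $V$ into $Y_*$.

Since $Y_*$ is HI, there are $u\in[u_n]$ and $v\in[v_n]$ such that
$$\norm{(I+S)u}=1,\qquad\norm{(I+S)u-(I+S')v}<\epsilon.$$
Then $1/2\leq\norm{u}\leq2$ and $\norm{v}\leq2$, so $\norm{u-v}\leq5\epsilon$ and $a(U,V)\leq10\epsilon$. Since $\epsilon$ was arbitrary, $Y$ is QI by (\ref{qi}). \pff

\pfof{dicho} Let $X$ be separable and near Hilbert, and let $W$ be given by Proposition \ref{nogap}. Apply Proposition \ref{restricted} to $X/W_\perp$. We obtain a quotient $Y$ of $X$ with a basis, and $Y^*\subset W$ contains no gap.

If $Y$ has the restricted QI property, then it is QI by Proposition \ref{unrestrict}. Otherwise its basis is unconditional. By (A), $Y$ contains neither $c_0$ nor $\ell_1$, so it is reflexive by James' theorem (\cite{LT}, Theorem 1.c.12). The two cases exclude each other because a space with an unconditional basis is decomposable. \pff

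\subsection{Quotients of spaces which are not near Hilbert}

In this subsection we prove the following.

\begin{prop}\label{far}
If $X$ is not near Hilbert, then it has quotients $Q_t$, $t\in\{0,1\}^\N$, with the following property. For each separable space $Z$, there are at most countably many $t$ such that $Q_t$ is isomorphic to a complemented subspace of $Z$.
\end{prop}

For subspaces this is a theorem of W. Cuellar Carrera \cite{Cu}. It combines A. Szankowski's spaces without the approximation property \cite{S} with a counting argument of Johnson and Szankowski \cite{JS}, and we use the same scheme. We give the details because the construction must be placed in $X^*$ and survive the passage to $w^*$-closures, and because $Z^*$ need not be separable.

By (A) and (C), fix $p\neq2$ such that $\ell_p$ is finitely representable in every finite codimensional subspace of $X^*$. Put $\delta=|1/p-1/2|$.

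Let $D_n=\{0,1\}^n$ be the set of words of length $n$. We write $|w|$ for the length of a word and denote concatenation by juxtaposition. For $m\geq2$ let $\Omega_m=D_m\times\{0,1\}^2$, with elements written $(u;i,j)$, and let $\Omega=\bigcup_m\Omega_m$. The {\em colour} of $(u;i,j)\in\Omega_m$ consists of $m$ modulo $3$, the last two letters of $u$, and the pair $(i,j)$. There are $48$ colours, and we identify them with the residues modulo $48$.

We partition $\Omega_m$ into {\em cells}. Two elements are in the same cell when they have the same colour $\kappa$ and their words agree
\begin{itemize}
\item at every position congruent to $\kappa$ modulo $48$, if $p<2$;
\item at every position not congruent to $\kappa$ modulo $48$, if $p>2$.
\end{itemize}
For $c\in\mathbb R^{\Omega_m}$, let $\norm{c}_m$ be the $\ell_p$-sum over the cells of the Euclidean norms of the restrictions of $c$. Let $\norm{\cdot}_m^*$ be the dual norm.

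\begin{lemm}\label{place}
There are biorthogonal families $(e(\omega))_{\omega\in\Omega}$ in $X^*$ and $(x(\omega))_{\omega\in\Omega}$ in $X$ such that, for each $m$,

i) $\norm{\sum_{\omega\in\Omega_m}c_\omega e(\omega)}\leq\norm{c}_m$ for every $c\in\mathbb R^{\Omega_m}$,

ii) $|f(\sum_{\omega\in\Omega_m}d_\omega x(\omega))|\leq10\norm{f}\norm{d}_m^*$ for every $d\in\{-1,0,1\}^{\Omega_m}$ and every $f$ in the $w^*$-closed span of $(e(\omega))_{\omega\in\Omega}$.
\end{lemm}

\pf We proceed by induction on $m$. At each step we choose the functionals $e(\omega)$, $\omega\in\Omega_m$, and one vector $x_d\in X$ for each $d\in\{-1,0,1\}^{\Omega_m}$.

Let $H$ be the span of the functionals chosen before step $m$. Take a finite dimensional $F\subset X$ which contains the vectors chosen before step $m$ and satisfies $\norm{h}\leq2\norm{h_{|F}}$ for $h\in H$. By Dvoretzky's theorem, $(\mathbb R^{\Omega_m},\norm{\cdot}_m)$ embeds almost isometrically into $\ell_p$. So we may choose the $e(\omega)$, $\omega\in\Omega_m$, in $F^\perp$ in such a way that every $g=\sum c_\omega e(\omega)$ satisfies
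$$\norm{c}_m/3\leq\norm{g}\leq\norm{c}_m.$$
For $h\in H$ we have $\norm{h}\leq2\norm{g+h}$, hence $\norm{g}\leq3\norm{g+h}$. The functional $g+h\mapsto\sum c_\omega d_\omega$ therefore has norm at most $9\norm{d}_m^*$. By Helly's lemma it is the evaluation at some $x_d$ with $\norm{x_d}\leq10\norm{d}_m^*$. This completes step $m$.

The functionals chosen at later steps vanish on $x_d$. Let $x(\omega)$ be the vector $x_d$ for $d$ the indicator function of $\{\omega\}$. The two families are then biorthogonal. For general $d$, the difference $x_d-\sum d_\omega x(\omega)$ is annihilated by all the $e(\omega)$, and so by their $w^*$-closed span. This gives ii). \pff

For a non-empty word $w$ and $k\in\{0,1\}$, define
\begin{align*}
z(w,k)&=\sum_{h}\big(e(w0;h,k)-e(w1;h,k)\big)+\sum_{a,b,h}e(wab;k,h),\\
\xi(w,k)&=\tfrac12\big(x(w0;0,k)-x(w1;0,k)\big),
\end{align*}
where $a,b,h$ range over $\{0,1\}$. Note that $\norm{z(w,k)}\leq12$. Let $V$ be the $w^*$-closed span of all the $z(w,k)$. Evaluating on these functionals shows that the families $(z(w,k))$ and $(\xi(w,k))$ are biorthogonal, and that for every non-empty word $v$,
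\begin{equation}\label{relation}
x(vab;i,j)-\xi(v,i)-(-1)^b\xi(va,j)\in V_\perp.
\end{equation}

For $t\in\{0,1\}^\N$, let $V_t\in\W(X)$ be the $w^*$-closed span of the functionals $z(w,t_{|w|})$, and let $Q_t=X/(V_t)_\perp$. For a bounded operator $T:V_t\to V$ and $n\geq1$, put
$$\beta_n^t(T)=2^{-n}\sum_{w\in D_n}\langle Tz(w,t_n),\xi(w,t_n)\rangle.$$

\begin{lemm}\label{trace}
Let $\alpha_n=240\cdot2^{-\delta\lfloor(n-1)/48\rfloor}$. Then $|\beta_{n+1}^t(T)-\beta_n^t(T)|\leq\alpha_n\norm{T}$.
\end{lemm}

\pf Write $i=t_n$ and $j=t_{n+1}$. For $v\in D_n$ and $a,b\in\{0,1\}$ let
$$y_{ab}(v)=(-1)^bz(va,j)-z(v,i)\in V_t.$$
Expand $\langle Ty_{ab}(v),x(vab;i,j)\rangle$ by means of (\ref{relation}). The mixed terms carry a factor $(-1)^b$ and cancel in the sum over $b$. Hence
\begin{equation}\label{telescope}
\sum_{a,b}\sum_{v\in D_n}\langle Ty_{ab}(v),x(vab;i,j)\rangle=2^{n+2}\big(\beta_{n+1}^t(T)-\beta_n^t(T)\big).
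\end{equation}

Fix $a$ and $b$. The colour $\kappa$ of $(vab;i,j)$ does not depend on $v\in D_n$. Let $P$ be the set of positions $r$, $1\leq r\leq n-1$, which are congruent to $\kappa$ modulo $48$. Partition $D_n$ into classes of words which agree outside $P$. Each class $B$ has $M=2^{|P|}\geq2^{\lfloor(n-1)/48\rfloor}$ elements. Fix $B$ and signs $(\epsilon_v)_{v\in B}$.

The elements $(vab;i,j)$, $v\in B$, lie in distinct cells if $p<2$, and in a single cell if $p>2$. By Lemma \ref{place} ii), the vector $\sum_{v\in B}\epsilon_vx(vab;i,j)$ acts on $V$ as a functional of norm at most $10M^{1-1/\min(p,2)}$.

Now $y_{ab}(v)$ is a signed sum of $24$ terms $e(vs;i',j')$. The signs, the pairs $(i',j')$ and the suffixes $s$, of length $1$, $2$ or $3$, do not depend on $v$. The two terms with $(s;i',j')=(ab;i,j)$ cancel. Consider any other term. The colour of $(vs;i',j')$ is constant as $v$ ranges over $B$, since the last letter of $v$ is fixed there. This colour differs from $\kappa$, by the length modulo $3$ if $|s|\neq2$, and by the other data if $|s|=2$. So the elements $(vs;i',j')$, $v\in B$, lie in a single cell if $p<2$, and in distinct cells if $p>2$. By Lemma \ref{place} i),
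$$\Big\|\sum_{v\in B}\epsilon_vy_{ab}(v)\Big\|\leq24M^{1/\max(p,2)}.$$
Averaging over all choices of signs, we obtain
\begin{align*}
\Big|\sum_{v\in B}\langle Ty_{ab}(v),x(vab;i,j)\rangle\Big|
&=\Big|\mathbb E_\epsilon\Big\langle T\sum_{v\in B}\epsilon_vy_{ab}(v),\sum_{v\in B}\epsilon_vx(vab;i,j)\Big\rangle\Big|\\
&\leq240\,M^{1-\delta}\norm{T}.
\end{align*}
There are $2^n/M$ classes for each of the four pairs $(a,b)$, so the lemma follows from (\ref{telescope}). \pff

\noindent{\it Proof of Proposition \ref{far}: } Suppose that $Q_t$ is isomorphic to a complemented subspace of the separable space $Z$ for all $t$ in an uncountable set $\Gamma$. Let $R_t:X\to Z$ be the quotient map onto $Q_t$ followed by the embedding. Let $J_t:V_t\to Z^*$ be the adjoint of a left inverse of the embedding. Then $R_t^*$ maps $Z^*$ into $V_t$, and $R_t^*J_t$ is the identity of $V_t$. Shrinking $\Gamma$, we may assume that all the $R_t$ and $J_t$ have norm at most some $K$.

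Choose $n$ with $K^2\sum_{m\geq n}\alpha_m<1/2$. Since $Z$ is separable, there are distinct $s,t\in\Gamma$ which agree in their first $n$ coordinates and satisfy
$$\norm{R_s\xi(w,t_n)-R_t\xi(w,t_n)}\leq\frac1{24K}\qquad(w\in D_n).$$
Let $T=R_s^*J_t:V_t\to V_s$, so that $\norm{T}\leq K^2$. For $w\in D_n$, writing $z=z(w,t_n)$ and $\xi=\xi(w,t_n)$, we have
$$\langle Tz,\xi\rangle=\langle J_tz,R_s\xi\rangle\geq\langle J_tz,R_t\xi\rangle-\frac{12K}{24K}=\frac12.$$
Thus $\beta_n^t(T)\geq1/2$.

There is $m>n$ with $s_m\neq t_m$. By biorthogonality $V_s$ annihilates $\xi(w,t_m)$ for all $w\in D_m$, so $\beta_m^t(T)=0$. But Lemma \ref{trace} gives $|\beta_m^t(T)-\beta_n^t(T)|<1/2$, a contradiction. \pff

\subsection{The number of quotients}

\pfof{count} Let $X$ be separable. If $X$ is not near Hilbert, then by Proposition \ref{far} each isomorphism class contains $Q_t$ for at most countably many $t$. So there are continuum many classes.

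If $X$ is near Hilbert, apply Theorem \ref{dicho}. In case i) we are done. In case ii), $X$ has a QI quotient $Y$ with a basis $(y_n)$. Enumerate the rationals as $(r_n)$, and for real $\theta$ let
$$Y_\theta=Y/[y_n:r_n<\theta].$$
Each $Y_\theta$ is infinite dimensional and QI. If $\theta<\theta'$, then $Y_{\theta'}$ is the quotient of $Y_\theta$ by a non-zero subspace. By Proposition \ref{proper} these two spaces are not isomorphic. \pff

\pfof{main} Let $X$ be separable and quotient homogeneous. By Theorem \ref{count} it has a reflexive quotient, so it is itself reflexive. Every subspace $E$ of $X^*$ is then the dual of $X/E_\perp$, and is therefore isomorphic to $X^*$. By Theorem \ref{homog}, $X^*$ is isomorphic to $\ell_2$, and so is $X$. \pff

\section{Remarks and open questions}

\numbered{Remark} Theorem \ref{count} allows results on subspaces to be transferred to quotients of arbitrary separable spaces. For instance, suppose that $X$ is separable and has fewer than continuum many quotients up to isomorphism. Let $Y$ be a reflexive quotient with an unconditional basis. Then $Y^*$ has fewer than continuum many subspaces up to isomorphism. By \cite{F2} it contains a minimal subspace $E$, that is, one which embeds into all of its own subspaces. Passing to a further subspace, we may assume that $E$ has an unconditional basis. Then $E^*$ is a reflexive quotient of $X$, with an unconditional basis, which is a quotient of each of its own quotients.

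\numbered{Remark} There is a separable space containing a complemented copy of every separable space with the bounded approximation property (\cite{LT}, Theorems 1.e.13 and 2.d.10). By Proposition \ref{far}, a separable space all of whose quotients have this property is near Hilbert. The conclusion of Theorem \ref{dicho} therefore holds for all such spaces.

\numbered{Question} Can a quotient homogeneous space be non-separable? We do not settle this. Theorem \ref{main} applies to every space which has a separable quotient, and so to all dual spaces by \cite{ADK}. A non-separable example would have to be a counterexample to the separable quotient problem. According to the recent preprint \cite{O} (see also \cite{A}), there are no such counterexamples if the continuum is real-valued measurable, while there is one under the continuum hypothesis. In the first case the separability assumption in Theorem \ref{main} can be dropped. We do not know whether it can be dropped in ZFC.

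\numbered{Question} Let $X$ be a separable space which is a quotient of each of its quotients. Must $X$ have a quotient with an unconditional basis? This is true when $X$ is near Hilbert. Indeed, by Theorem \ref{dicho} the only alternative is that $X$ has a QI quotient. Then $X$ would be QI, and it would be a quotient of $X/M$ with $\dim M=1$, contrary to Proposition \ref{proper}.

\end{document}
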